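\documentclass[12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsfonts, amssymb, amsmath, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}
\title[Holmgren's theorem beyond quasianalyticity]{Holmgren's uniqueness theorem beyond quasianalyticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Denjoy--Carleman classes in which Holmgren's uniqueness theorem is true. Under the usual stability assumptions on the weight sequence $M_p$, every noncharacteristic linear system with coefficients of class $\{M_p\}$ has the unique continuation property for distributional solutions if and only if the class contains none of the Denjoy classes $\{p!(\log p)^{sp}\}$ with $s>1$. The same condition characterizes the uniqueness of solutions of class $\{M_p\}$ to all noncharacteristic nonlinear Cauchy problems. It is strictly weaker than quasianalyticity. Thus Holmgren's theorem, linear and nonlinear, holds in some classes that contain cut-off functions, without any assumption on the characteristic roots and without pseudoconvexity.
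\end{abstract}
\maketitle

\section{Introduction}
The theory of uniqueness for the Cauchy problem goes back to E.~Holmgren \cite{Holmgren}. His theorem says that a solution of a linear system with real analytic coefficients which vanishes on one side of a noncharacteristic hypersurface vanishes in a neighborhood of it. Nothing else is required of the operator or of the surface, and the solution may be a distribution \cite[Thm.\ 8.6.5]{HormanderI}. The theorem remains true for quasianalytic coefficients, as shown by S.~F\"urd\"os \cite{Furdos} on the basis of work of L.~H\"ormander \cite{Hormander93}. That proof uses that the normals to the support of a distribution belong to its quasianalytic wave front set, a fact which has no counterpart in a class with cut-off functions.

For smooth coefficients the theorem is false \cite{Plis,DeGiorgi}, and there are counterexamples in the Gevrey classes of every order greater than one \cite{Leray,Hormander75}. The uniqueness theorems proved by Carleman estimates need conditions on the characteristic roots or some form of pseudoconvexity \cite[Ch.\ 28]{HormanderIV}, also when the coefficients are analytic in part of the variables \cite{Tataru,RZ}. For nonlinear analytic equations, uniqueness holds in the scalar first order case \cite{BGT,Metivier85}. G.~M\'etivier \cite{Metivier93} showed that it fails for smooth solutions of systems, and H\"ormander \cite{Hormander00} gave an example of Gevrey class. See \cite{LL} for a recent discussion.

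Our starting point is the work of A.~Debrouwere, H.~Vernaeve, and J.~Vindas. With Cauchy problems among their motivations, they constructed nonlinear theories of non-quasianalytic ultradistributions \cite{DVV1} and of infrahyperfunctions \cite{DVV2} of class $\{M_p\}$. Their embeddings preserve the product of functions of class $\{M_p\}$ and are optimal in this respect. It is therefore a basic question for such a theory whether the solutions of class $\{M_p\}$ of a nonlinear system are determined by their Cauchy data. By linearization, this leads to Holmgren's theorem for coefficients of class $\{M_p\}$. In this paper we settle both questions. One might expect quasianalyticity to be the dividing line, but it is not. We prove that each of the two uniqueness statements holds for all noncharacteristic systems if and only if
\begin{equation}\label{criterion}
\liminf_{p\to\infty}\frac{\log\big((M_p/p!)^{1/p}\big)}{\log\log p}\le 1
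\end{equation}
(Theorem \ref{characterization}). For example, they hold in the non-quasianalytic class given by $p!(\log p)^p(\log\log p)^{2p}$. If the order and the size of the system are fixed, they even hold in the Denjoy class $\{p!(\log p)^{sp}\}$ for some $s>1$ (Theorem \ref{main}).

The reason is the following. If the coefficients are holomorphic in a strip of width $\rho$, classical arguments propagate smallness in steps of length comparable to $\rho$, and summing these lengths over all scales gives the Denjoy--Carleman series. We show that one can take steps of length $\rho^{1-\kappa}$ for some $\kappa>0$. To this end we maximize a weighted FBI transform of the solution over complex frequencies. The equation forces the maximum point to be almost characteristic, whereas our weight, which is built from the derivatives of the principal symbol, keeps it away from the characteristic set. Exponential weights for the FBI transform are a standard tool \cite{Sjostrand,Martinez}, and weights that damp high frequencies are used in \cite{Tataru,RZ}. The idea of letting the solution select the linear weight occurs in T.~Wolff's work \cite{Wolff}. Our use of subharmonicity is modeled on the Ehrenpreis--Malgrange lemma on division by a polynomial \cite[Sect.\ 7.3]{HormanderI}.

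The plan of the paper is the following. Section \ref{prelim} contains the notation and what we need about weight sequences. In Section \ref{sect-propagation} we prove the propagation estimate. It is iterated in Section \ref{sect-uniqueness} to obtain the linear and nonlinear uniqueness theorems. In Section \ref{sect-optimality} we construct counterexamples in all Denjoy classes with $s>1$, which shows that \eqref{criterion} is necessary.

\section{Weight sequences and ultradifferentiable functions}\label{prelim}
We follow the notation of \cite{DVV2}. Let $(M_p)_{p\in\N_0}$ be a sequence of positive numbers with $M_0=1$. A smooth function $\varphi$ on an open set $\Omega\subseteq\R^d$ is \emph{of class} $\{M_p\}$ if for every $K\Subset\Omega$ there are $C,h>0$ such that $|\varphi^{(\alpha)}|\le Ch^{|\alpha|}M_{|\alpha|}$ on $K$ for all $\alpha$. These functions form the space $\mathcal E^{\{M_p\}}(\Omega)$. We write $N_p\subset M_p$ if $N_p\le Ch^pM_p$ for some $C,h>0$. Throughout the paper we assume:
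\begin{itemize}
\item[$(M.1)^*$] $M_p/p!$ is logarithmically convex,
\item[$(M.2)'$] $M_{p+1}\le AH^{p+1}M_p$, $p\in\N_0$, for some $A,H\ge1$.
\end{itemize}
Then $(M_p/p!)^{1/p}$ is nondecreasing. The class contains the real analytic functions and is stable under products, differentiation, and composition \cite{Roumieu}. By the Denjoy--Carleman theorem it is quasianalytic if $\sum M_{p-1}/M_p=\infty$, and otherwise it contains cut-off functions \cite[Thms.\ 1.3.8 and 1.4.2]{HormanderI}.

The \emph{Denjoy sequences}
$$
N^s_p=p!\,(\log(p+e))^{sp},\qquad s>1,
$$
satisfy both assumptions and are non-quasianalytic. Condition \eqref{criterion} is equivalent to
\begin{itemize}
\item[$(U)$] $N^s_p\not\subset M_p$ for every $s>1$.
\end{itemize}
All quasianalytic sequences satisfy $(U)$. So does the non-quasianalytic sequence
$$
M_p=p!\prod_{j=1}^p\log(j+e)\big(\log\log(j+e^e)\big)^2 .
$$

We set $D=-i\partial$, $\widehat\varphi(\xi)=\int\varphi(x)e^{-ix\xi}\dd x$, $\jb\theta=(1+|\theta|^2)^{1/2}$, and $e_1=(1,0,\dots,0)$. Products of vectors are bilinear. A function on $\R^d$ is \emph{rapidly decreasing} if it is $O(\jb{k}^{-j})$ for every $j$. Condition $(U)$ will be used through the next lemma.

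\begin{lemma}\label{scales}
Let $s>1$ and $N^s_p\not\subset M_p$. Let $\mathcal A\subset\mathcal E^{\{M_p\}}(\Omega)$ be finite and let $\chi\in\mathcal E^{\{N^s_p\}}(\Omega)$ have compact support. There are $\omega:\R^d\to[0,\infty)$ and $c>0$ such that $e^{\omega}\widehat{\chi a}$ is rapidly decreasing for each $a\in\mathcal A$, and
\begin{equation}\label{goodscale}
\omega(k)\ge\min\{2\rho|k|,\ \exp(c\rho^{-1/s})\}-1,\qquad k\in\R^d,
\end{equation}
for all $\rho$ in a sequence of positive numbers tending to $0$.
\end{lemma}
\begin{proof}
Put $M'_p=\max\{M_p,N^s_p\}$ and $M'(t)=\sup_p\log(t^p/M'_p)$. As $(M'_p/p!)^{1/p}$ is nondecreasing, Leibniz' rule shows that the functions $\chi a$ are of class $\{M'_p\}$. Integration by parts gives $|\widehat{\chi a}(k)|\le Ce^{-M'(c_1|k|)}$ for some $c_1>0$. The first assertion therefore holds with $\omega(k)=M'(c_1|k|)/2$.

There are infinitely many $j$ with $M_j\le N^s_j$. For such a $j$ and $\ell=(\log(j+e))^s$ we have $M'_p\le(p\ell)^p$ for $p\le j$. The choice $p=\min\{j,\lfloor t/(e\ell)\rfloor\}$ yields $M'(t)\ge\min\{j,t/(e\ell)\}-1$. With $\rho=c_1/(4e\ell)$ we obtain $\omega(k)\ge\min\{2\rho|k|,j/2\}-1$. Since $j+e=\exp(\ell^{1/s})$, this implies \eqref{goodscale} for large $j$.
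\end{proof}

By an \emph{$r\times r$ system of order} $m\ge1$ we mean an operator $P=\sum_{|\alpha|\le m}a_\alpha(x)D^\alpha$ whose coefficients are complex $r\times r$ matrices. Its characteristic polynomial
$$
q(x,\xi)=\det\sum_{|\alpha|=m}a_\alpha(x)\xi^\alpha
$$
is homogeneous in $\xi$ of degree $n=mr$.

\section{Propagation of smallness}\label{sect-propagation}
The following data are fixed in this section. Let $P$ be an $r\times r$ system of order $m$ with coefficients in $\mathcal D(\R^d)$, and let $\omega\ge0$ be such that all $e^\omega\widehat{a_\alpha}$ are rapidly decreasing. Let $u\in\mathcal E'(\R^d)^r$ have order at most $\nu$, and let $K$ be a compact neighborhood of $\supp u$. We assume that, for some $T\in\R$,
\begin{equation}\label{standing}
q(x,e_1)\ne0\quad\mbox{for }x\in K,\qquad\qquad Pu=0\quad\mbox{in }\{x_1<T\}.
\end{equation}
We also fix $b_0<b_1<T$ with $K\subset\{x_1\ge b_0+1\}$, and a number
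\begin{equation}\label{kappa}
0<\kappa<\frac1{2^{n+1}-2}.
\end{equation}
For $\gamma,\rho>0$ and $b\in\R$, we say that $u$ has the property $S_\rho(\gamma,b)$ if
$$
|\widehat u(\xi-i\gamma e_1)|\le e^{\rho|\xi|-\gamma b},\qquad\xi\in\R^d .
$$
It expresses that, apart from high frequencies, $u$ is small in $\{x_1<b\}$. We show that halving $\gamma$ allows one to increase $b$ by $\rho^{1-\kappa}$.

\begin{proposition}\label{step}
There is $\rho_0>0$ with the following property. Let $0<\rho\le\rho_0$, $\varepsilon=\rho^\kappa$, and $b\in[b_0,b_1]$. Suppose that $\lambda\ge\rho^{-2}$ satisfies
\begin{equation}\label{omega}
\omega(k)\ge\min\{2\rho|k|,\lambda\}-1,\qquad k\in\R^d .
\end{equation}
Then $S_\rho(4\varepsilon\lambda,b)$ implies $S_\rho(2\varepsilon\lambda,b+\rho^{1-\kappa})$.
\end{proposition}

In the rest of this section we work under these hypotheses and assume that $S_\rho(4\varepsilon\lambda,b)$ holds. The constants $C,c>0$ depend only on the fixed data. The symbol $o(\cdot)$ refers to $\rho\to0$, uniformly in all other parameters, and $\rho$ is tacitly taken small enough. A translation reduces matters to $b=0$. It does not affect the uniformity of the constants, because $b$ lies in a compact interval. After the translation, $\supp Pu\subset\{x_1\ge T-b_1\}$. Set
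$$
L=\rho\lambda .
$$
Then $L\ge1/\rho$ and $\lambda\le L^2$, so that $\log\lambda=o(L)$, while $L=o(\varepsilon\lambda)$. We consider complex frequencies in the set
$$
\Sigma=\{\Theta=\theta-ig\varepsilon e_1\,:\,\theta\in\R^d,\ 1\le g\le3\},
$$
and $\theta$, $g$ will always be related to $\Theta$ in this way. For $w\in\mathcal E'(\R^d)^r$ define
$$
V[w](x,\Theta)=\big\langle w(y),\,e^{-\lambda(y-x)^2/2-i\lambda y\Theta}\big\rangle,\qquad V=V[u].
$$
These are entire functions of $(x,\Theta)$. The proof of Proposition \ref{step} rests on two lemmas.

\begin{lemma}\label{size}
For $x\in\R^d$ and $\Theta\in\Sigma$,
\begin{align}
|V(x,\Theta)|&\le\jb\theta^\nu\exp\big(o(\lambda)-\lambda\dist(x,K)^2/4\big),\label{crude}\\
|V(x,\Theta)|&\le\exp\big(4L\jb\theta/5\big).\label{fine}
\end{align}
\end{lemma}
\begin{proof}
For $y\in K$, the derivatives of order at most $\nu$ of the test function are bounded by $C\lambda^\nu\jb\theta^\nu\exp(C\varepsilon\lambda-\lambda|y-x|^2/4)$. This proves \eqref{crude}.

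Fix $\theta\in\R^d$. The function $F(z)=\widehat u(\lambda(\theta+ze_1))e^{-Lz^2/\varepsilon}$ is holomorphic and bounded on the strip $-4\varepsilon\le\im z\le0$. Since $|\widehat u(\xi)|\le C\jb\xi^\nu$ on $\R^d$, we have, for real $t$,
$$
|F(t)|\le\exp\big(o(L)(\jb\theta+|t|)-Lt^2/\varepsilon\big)\le\exp\big(o(L)\jb\theta\big).
$$
On the other edge, $S_\rho(4\varepsilon\lambda,0)$ gives
$$
|F(t-4i\varepsilon)|\le\exp\big(L|\theta|+L|t|-Lt^2/\varepsilon+16L\varepsilon\big)\le\exp(L|\theta|+17L\varepsilon).
$$
By the three lines theorem,
$$
|\widehat u(\lambda\Theta)|\le|F(-ig\varepsilon)|\le\exp\big((3/4+o(1))L\jb\theta\big),\qquad\Theta\in\Sigma.
$$
We insert this into the formula
$$
V(x,\Theta)=\Big(\frac{\lambda}{2\pi}\Big)^{d/2}\int_{\R^d}\widehat u(\lambda(\Theta+\eta))e^{i\lambda x\eta-\lambda|\eta|^2/2}\dd\eta .
$$
As $\jb{\theta+\eta}\le\jb\theta+|\eta|$ and $L|\eta|-\lambda|\eta|^2/4\le\rho L$, we obtain \eqref{fine}.
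\end{proof}

The second lemma is the only place where the equation is used. It says that a point at which $|V|$ is maximal up to a slowly varying weight is almost characteristic.

\begin{lemma}\label{characteristic}
Let $x_0\in\R^d$ and $\Theta_0\in\Sigma$ with $|\re\Theta_0|\le25$, and put $V_0=V(x_0,\Theta_0)$. Suppose that $|V_0|\ge e^{-4L}$ and
\begin{equation}\label{maximal}
|V(x,\Theta_0+\eta)|\le|V_0|\,e^{L|x-x_0|+2L|\eta|},\qquad x,\eta\in\R^d .
\end{equation}
Then $|q(x_0,\Theta_0)|\le C\rho$.
\end{lemma}
\begin{proof}
Let $E(\eta)=(1+|\eta|)^\nu\exp(\min\{2L|\eta|,\lambda\})$. From \eqref{maximal}, \eqref{crude}, and the lower bound for $|V_0|$ we get
\begin{equation}\label{envelope}
|V(x,\Theta_0+\eta)|\le C|V_0|E(\eta),\qquad |x-x_0|\le1/L,\ \eta\in\R^d,
\end{equation}
for real $x$. The identity
$$
V(x+iy,\Theta)=e^{\lambda|y|^2/2-i\lambda xy}\,V(x,\Theta-y),\qquad x,y\in\R^d,
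$$
together with $\lambda\le L^2$ shows that \eqref{envelope} persists for complex $x$, with a larger $C$. By Cauchy's inequalities,
\begin{equation}\label{derivatives}
|D_x^\beta V(x_0,\Theta_0+\eta)|\le CL^{|\beta|}|V_0|E(\eta),\qquad|\beta|\le m.
\end{equation}
Moreover, $\nabla_\eta\big(e^{i\lambda x\eta}V(x,\Theta_0+\eta)\big)=e^{i\lambda x\eta}D_xV(x,\Theta_0+\eta)$. Integrating along the segment from $0$ to $\eta$, we find
\begin{equation}\label{phase}
|V(x_0,\Theta_0+\eta)-e^{-i\lambda x_0\eta}V_0|\le CL|\eta|\,|V_0|E(\eta).
\end{equation}

We have $V[D^\alpha u]=(\lambda\Theta+D_x)^\alpha V$. Fourier inversion for $a_\alpha$ thus gives
$$
V[a_\alpha D^\alpha u](x_0,\Theta_0)=\frac1{(2\pi)^d}\int_{\R^d}\widehat{a_\alpha}(k)\,\big((\lambda\Theta_0-k+D_x)^\alpha V\big)(x_0,\Theta_0-k/\lambda)\dd k .
$$
Notice that $|k|+L\le\rho\lambda(1+|k|)$. Hence, by \eqref{derivatives} and \eqref{phase}, the factor that multiplies $\widehat{a_\alpha}(k)$ differs from $(\lambda\Theta_0)^\alpha e^{ikx_0}V_0$ by at most
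$$
C\rho\lambda^{|\alpha|}(1+|k|)^m|V_0|E(k/\lambda)\le C\rho\lambda^{|\alpha|}(1+|k|)^{m+\nu}e^{\omega(k)}|V_0|,
$$
where we used \eqref{omega}. We integrate, sum over $\alpha$, and use $1/\lambda\le\rho$ for the terms with $|\alpha|<m$. The result is
$$
\Big|V[Pu](x_0,\Theta_0)-\lambda^m\sum_{|\alpha|=m}a_\alpha(x_0)\Theta_0^\alpha\,V_0\Big|\le C\rho\lambda^m|V_0| .
$$
Since $\supp Pu\subset\{x_1\ge T-b_1\}$ and $L=o(\varepsilon\lambda)$,
$$
|V[Pu](x_0,\Theta_0)|\le C\lambda^{\nu+m}e^{-\varepsilon\lambda(T-b_1)/2}\le e^{-4L}\le\rho\lambda^m|V_0| .
$$
So the matrix $\sum_{|\alpha|=m}a_\alpha(x_0)\Theta_0^\alpha$, whose norm is bounded, has a singular value not exceeding $C\rho$. The bound for its determinant follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{step}]
Write $q_j=\partial_{\xi_1}^jq$. Fix $\psi\in\mathcal D(\R^d)$ with $\psi\ge0$ and $\psi(\theta)=1$ for $|\theta|\le26$, and set
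$$
W(x,\Theta)=c_0\,\psi(\re\Theta)\sum_{j=0}^{n-1}|q_j(x,\Theta)| .
$$
We choose the constant $c_0>0$ so small that, for $x\in\R^d$ and $|\im\Theta|\le1$, the function $W$ is bounded by $1$ and has Lipschitz constant at most $1$. Define
$$
\Phi(x,\Theta)=\frac1L\log|V(x,\Theta)|-\jb\theta-20(g-2)^2+W(x,\Theta),\qquad(x,\Theta)\in\R^d\times\Sigma .
$$
We suppose that $S_\rho(2\varepsilon\lambda,\rho^{1-\kappa})$ fails and derive a contradiction.

STEP I: \emph{The set $\{\Phi\ge-4\}$ is not empty.} As $\varepsilon\lambda\rho^{1-\kappa}=L$, there is $\Theta=\theta-2i\varepsilon e_1$ such that
$$
e^{L|\theta|-2L}<|\widehat u(\lambda\Theta)|=\Big(\frac\lambda{2\pi}\Big)^{d/2}\Big|\int_{\R^d}V(x,\Theta)\dd x\Big| .
$$
By \eqref{crude}, the points with $\dist(x,K)\ge1$ contribute at most $\jb\theta^\nu e^{-\lambda/5}$ to the right-hand side. This is less than half of the left-hand side. Hence $|V(x,\Theta)|\ge e^{L|\theta|-2L-o(L)}$ for some $x$, and $\Phi(x,\Theta)\ge-3-o(1)$.

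STEP II: \emph{$\Phi$ has a maximum point $(x_0,\Theta_0)$, and $|q(x_0,\Theta_0)|\le C\rho$.} By \eqref{fine}, we have $\Phi\le1-\jb\theta/5-20(g-2)^2$. On the set $\{\Phi\ge-4\}$ it follows that
\begin{equation}\label{location}
|\theta|\le25,\qquad|g-2|\le\tfrac12,\qquad|V(x,\Theta)|\ge e^{-4L},\qquad\dist(x,K)=o(1).
\end{equation}
Here the third bound comes from the definition of $\Phi$, and it implies the last one by \eqref{crude}. The set is therefore compact, and $\Phi$ attains its maximum at some point $(x_0,\Theta_0)$ of it. The inequality $\Phi(x,\Theta_0+\eta)\le\Phi(x_0,\Theta_0)$ yields \eqref{maximal}, so Lemma \ref{characteristic} applies.

STEP III: \emph{$|q(x_0,\Theta_0)|\ge c\,\varepsilon^{2^{n+1}-2}$.} Let $0\le h\le\varepsilon/2$. By \eqref{location}, the circle $\{\Theta_0+ze_1:|z|=h\}$ lies in $\Sigma$, and $\psi(\re\Theta)=1$ on it. We compare the mean of each term of $\Phi(x_0,\cdot)$ over this circle with its value at the center. The function $\log|V|$ is subharmonic in $z$, so its mean is not smaller. The mean of $\jb\theta+20(g-2)^2$ exceeds the central value by at most $h^2+10h^2/\varepsilon^2\le11h^2/\varepsilon^2$. Put $\mu_j=|q_j(x_0,\Theta_0)|$. By Cauchy's formulas, the mean of $|q_j|$ is at least $\max\{\mu_j,h\mu_{j+1}\}$. Since $\Phi$ is maximal at the center, we conclude that
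$$
c_0(h\mu_{j+1}-\mu_j)\le11h^2/\varepsilon^2,\qquad0\le j<n .
$$
The $\mu_j$ are bounded, so we may take $h=c_0\varepsilon^2\mu_{j+1}/22$. This gives
$$
\mu_j\ge\frac{c_0}{44}\,\varepsilon^2\mu_{j+1}^2,\qquad0\le j<n .
$$
Finally, $\mu_n=n!\,|q(x_0,e_1)|\ge c$ by \eqref{standing} and \eqref{location}. Induction yields $\mu_{n-j}\ge c\,\varepsilon^{2^{j+1}-2}$ for $0\le j\le n$, and the case $j=n$ is the claim.

In view of \eqref{kappa}, STEP II and STEP III contradict each other for small $\rho$.
\end{proof}

\section{The uniqueness theorems}\label{sect-uniqueness}
We now iterate Proposition \ref{step} at the scales supplied by Lemma \ref{scales}. Set
$$
s_n=1+\frac1{2^{n+1}-3}.
$$
The hypothesis on $M_p$ in our main theorem holds for every $n$ under condition $(U)$. For a given $n$, it also holds for the Denjoy sequences $N_p^{s'}$ with $1<s'<s_n$.

\begin{theorem}\label{main}
Let $P$ be an $r\times r$ system of order $m$ with coefficients in $\mathcal E^{\{M_p\}}(\Omega)$. Suppose that $N^s_p\not\subset M_p$ for some $s\in(1,s_n)$, where $n=mr$. Let $x_0\in\Omega$ and let $\varphi\in C^1(\Omega)$ be real-valued with $q(x_0,{\rm d}\varphi(x_0))\ne0$. If $u\in\mathcal D'(\Omega)^r$ satisfies $Pu=0$ and vanishes in $\{\varphi<\varphi(x_0)\}$, then $u$ vanishes in a neighborhood of $x_0$.
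\end{theorem}
\begin{proof}
STEP I: \emph{Reduction to the setting of Section \ref{sect-propagation}.} We use Holmgren's convexification. After an affine change of variables, $x_0=0$ and ${\rm d}\varphi(0)=e_1$. Choose $0<\sigma<1$ such that $q(x,e_1+\eta)\ne0$ for $x$ near $0$ and real $\eta$ with $|\eta|\le2\sigma$. Write $x=(x_1,x')$ and let $\Omega'=\{|x_1|<R,\ |x'|<R\}$. If $R$ is small, then $x_1\ge-\sigma R/4$ on $\Omega'\cap\supp u$, and the level sets of
$$
y_1=x_1+\sigma|x'|^2/R
$$
are noncharacteristic in $\Omega'$. Put $T=\sigma R/2$. On $\Omega'\cap\supp u\cap\{y_1\le T\}$ we have $|x_1|\le R/2$ and $|x'|^2\le3R^2/4$, so this set is compact in $\Omega'$. We multiply $u$ by a function in $\mathcal D(\Omega')$ that equals $1$ near it. The new distribution, again called $u$, agrees with the old one in $\Omega'\cap\{y_1<T\}$.

We take $(y_1,x')$ as coordinates and rename them $x$. The coefficients remain of class $\{M_p\}$. Let $K\Subset\Omega'$ be a compact neighborhood of $\supp u$. We multiply the coefficients by a cut-off function of class $\{N^s_p\}$ that is compactly supported in $\Omega'$ and equals $1$ near $K$. Then \eqref{standing} holds, and Lemma \ref{scales} provides $\omega$. It suffices to show that $u=0$ in $\{x_1<b_1\}$, where $b_1=T/2$. Fix $b_0<b_1$ as in Section \ref{sect-propagation}. Since $s<s_n$, we can choose $\kappa$ as in \eqref{kappa} with $1-\kappa<1/s$.

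STEP II: \emph{$S_\rho(2\rho^{\kappa-2},b_1)$ holds for all small $\rho$ that satisfy \eqref{goodscale}.} Let $\varepsilon=\rho^\kappa$, $J=\lceil(b_1-b_0)\rho^{\kappa-1}\rceil$, and $\lambda_j=2^{J-j}\rho^{-2}$ for $0\le j\le J$. We have
$$
\log\lambda_j\le C\rho^{\kappa-1}=o(\rho^{-1/s}).
$$
Thus \eqref{goodscale} implies \eqref{omega} for every $\lambda_j$. For $\gamma\ge1/\rho$ and small $\rho$,
$$
|\widehat u(\xi-i\gamma e_1)|\le C(1+|\xi|+\gamma)^\nu e^{-\gamma(b_0+1)}\le C\gamma^{2\nu}e^{\rho|\xi|-\gamma(b_0+1)}\le e^{\rho|\xi|-\gamma b_0}.
$$
In particular, $S_\rho(2\varepsilon\lambda_0,b_0)$ holds. Proposition \ref{step} successively gives $S_\rho(2\varepsilon\lambda_j,b_0+j\rho^{1-\kappa})$ for $j=1,\dots,J$. The last of these properties implies the claim.

STEP III: \emph{$u=0$ in $\{x_1<b_1\}$.} Let $\gamma=2\rho^{\kappa-2}$ and $\mu=\gamma/\rho\le\gamma^2$. Let $u_\mu$ be the convolution of $u$ with $(\mu/2\pi)^{d/2}e^{-\mu|x|^2/2}$. We shift the contour in the Fourier inversion formula for $u_\mu$ to $\R^d-i\gamma e_1$. By STEP II,
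$$
|u_\mu(x)|\le\int_{\R^d}\exp\Big(\gamma(x_1-b_1)+\rho|\xi|+\frac{\gamma^2-|\xi|^2}{2\mu}\Big)\dd\xi\le C\gamma^d e^{\gamma(x_1-b_1+2\rho)} .
$$
Let $\rho\to0$ along the sequence from Lemma \ref{scales}. Then $u_\mu\to0$ locally uniformly in $\{x_1<b_1\}$, while $u_\mu\to u$ in the sense of distributions.
\end{proof}

Next, we consider nonlinear systems
\begin{equation}\label{nonlinear}
F(x,j^mu(x))=0,\qquad j^mu=(\partial^\alpha u)_{|\alpha|\le m}.
\end{equation}
Here $u$ and $F=F(x,(z_\alpha)_{|\alpha|\le m})$ take values in $\R^r$, and $F$ is defined on an open set. Complex systems are included by separating real and imaginary parts.

\begin{corollary}\label{cor-nonlinear}
Let $M_p$ be as in Theorem \ref{main} and let $F$ be of class $\{M_p\}$. Let $u,v$ be solutions of \eqref{nonlinear} of class $\{M_p\}$ near $x_0$, and let $\varphi$ be a real-valued $C^1$ function such that
$$
\det\sum_{|\alpha|=m}\frac{\partial F}{\partial z_\alpha}(x_0,j^mu(x_0))\,({\rm d}\varphi(x_0))^\alpha\ne0 .
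$$
If $u=v$ in $\{\varphi<\varphi(x_0)\}$, then $u=v$ in a neighborhood of $x_0$.
\end{corollary}
\begin{proof}
The jets of $u$ and $v$ agree at $x_0$. Near $x_0$ we therefore have $\sum a_\alpha\partial^\alpha(u-v)=0$, where
$$
a_\alpha(x)=\int_0^1\frac{\partial F}{\partial z_\alpha}\big(x,t\,j^mu(x)+(1-t)j^mv(x)\big)\dd t .
$$
These coefficients are of class $\{M_p\}$, by stability under differentiation and composition. Theorem \ref{main} applies.
\end{proof}

\section{Non-uniqueness in the Denjoy classes}\label{sect-optimality}
In this section we show that $(U)$ cannot be weakened, even if the principal part has polynomial coefficients and the solution is as regular as the coefficients. As in the classical counterexamples \cite{Plis,DeGiorgi,Hormander75}, the solution is assembled from waves whose frequencies increase towards the initial surface. So close to quasianalyticity, compactly supported transitions between the waves are too costly, and we use holomorphic ones.

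\begin{theorem}\label{counterexample}
Let $s>1$. There are $t_*>0$, a square matrix $A_1(t)$ that is affine in $t$, a constant matrix $A_2$, and a matrix $Q$ and a vector $w$ with entries in $\mathcal E^{\{N^s_p\}}((-\infty,t_*)\times\R^2)$ such that
\begin{equation}\label{system}
\partial_tw=A_1(t)D_{x_1}w+A_2D_{x_2}w+Q(t,x)w,
\end{equation}
and such that $w(t,x)=0$ precisely when $t\le0$.
\end{theorem}

We may assume that $s\le2$. Fix $a\ge1$ and a positive integer $m\equiv3\pmod4$ so large that
$$
\beta(1+1/a)<s,\qquad\mbox{where }\beta=1+1/m.
$$
Define $m\times m$ matrices $J_0,J_1$ by
$$
J_0(y_0,\dots,y_{m-1})=(y_1,\dots,y_{m-1},0),\qquad J_1(y_0,\dots,y_{m-1})=(0,\dots,0,y_0).
$$
We begin with the profile of the waves.

\begin{lemma}\label{profile}
There are entire functions $Y,Z:\C\to\C^m$ such that $Y'(z)=(J_0+zJ_1)Y(z)$, $Z\cdot Y=1$, and
$$
|Y(z)|\le Ce^{-c|\re z|^\beta+C|\im z|^\beta},\qquad|Z(z)|\le Ce^{C|z|^\beta}.
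$$
\end{lemma}
\begin{proof}
Let $y(z)=\int_\R\exp(iz\sigma-\sigma^{m+1}/(m+1))\dd\sigma$. Integration by parts gives $y^{(m)}=i^{m+1}zy=zy$. So $Y=(y,y',\dots,y^{(m-1)})$ solves the equation, and $Y(0)\ne0$. For real $\sigma,\eta$ we have $\re(\sigma+i\eta)^{m+1}\ge\sigma^{m+1}/2-C\eta^{m+1}$. We shift the contour to $\R+i\eta$ with $\eta=c_1\operatorname{sgn}(\re z)|\re z|^{1/m}$ and $c_1>0$ small. This gives the stated bound for $y$, and Cauchy's inequalities give it for $Y$.

Let $Z$ solve $Z'=-{}^t(J_0+zJ_1)Z$ with $Z(0)\cdot Y(0)=1$. Then $Z\cdot Y=1$. For $R\ge1$ and $G=\operatorname{diag}(R^{j/m})_{0\le j<m}$, the matrix $G^{-1}(J_0+zJ_1)G$ has norm at most $R^{1/m}$ when $|z|\le R$. Gronwall's inequality for $GZ$ yields $|Z(z)|\le CRe^{R^\beta}$ on that disc.
\end{proof}

For $\re t>0$ we set
$$
\tau(t)=t^{-a},\qquad\Lambda(t)=e^{\tau(t)},\qquad f(t)=e^{-\Lambda(t)}.
$$
For $0<t<t_*$ and $x\in\R^2$, let $\Delta(t,x)\subset\C^3$ be the polydisc with center $(t,x)$ and radius $\tau(t)^{-s}$. From now on $o(\cdot)$ refers to $t_*\to0$. Since $s>1+1/a$, the function $\tau$ differs on $\Delta(t,x)$ from its central value by $o(1)$. Hence $\Lambda$ differs from its central value by a factor $1+o(1)$. \emph{All estimates below are meant to hold on $\Delta(t,x)$, uniformly in $(t,x)$, with the majorants evaluated at the center.} For instance,
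\begin{equation}\label{f}
|f|+|f'|\le e^{-(1-o(1))\Lambda},\qquad|1/f|\le e^{(1+o(1))\Lambda}.
\end{equation}

\begin{lemma}\label{flat}
Let $F$ be holomorphic on the union of the polydiscs, with $|F|\le Ce^{-c\Lambda}$ for some $C,c>0$. Then its restriction to $(0,t_*)\times\R^2$, extended by $0$ for $t\le0$, is of class $\{N^s_p\}$.
\end{lemma}
\begin{proof}
Cauchy's inequalities give $|F^{(\alpha)}(t,x)|\le Cp!\,\tau^{sp}\exp(-ce^\tau)$ for $|\alpha|=p$. So the extension is smooth. Writing $e^\tau=(p+e)y$, we have
$$
\tau^{sp}\exp(-ce^\tau)\le(\log(p+e))^{sp}\big((1+\log^+y)^se^{-cy}\big)^p\le C^p(\log(p+e))^{sp}. \qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{counterexample}]
The construction depends on a number $B\ge1$, an integer $l\ge20$, a number $\Gamma\ge1$, and $t_*$, which are chosen in this order. Put $h=1/l$. For integers $k\ge l$ let
$$
\tau_k=kh,\quad t_k=\tau_k^{-1/a},\quad\Lambda_k=e^{\tau_k},\quad d_k=\tau_k^{-1-1/a},\quad\lambda_k=B\Lambda_kd_k^{-\beta}.
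$$
We write $v_k=\tau(t)-\tau_k$, where $t$ is the center of the polydisc under consideration. Thus $\Lambda=\Lambda_ke^{v_k}$.

STEP I: \emph{The waves.} With $G_k=\operatorname{diag}(\lambda_k^{j/(m+1)})_{0\le j<m}$, define
\begin{align*}
Y_k(t,x)&=e^{i\lambda_k(x_1+t_kx_2)}\,G_k^{-1}Y\big(\lambda_k^{1/\beta}(t-t_k)\big),\\
Z_k(t,x)&=e^{-i\lambda_k(x_1+t_kx_2)}\,G_kZ\big(\lambda_k^{1/\beta}(t-t_k)\big).
\end{align*}
Then $Z_k\cdot Y_k=1$ and $\partial_tY_k=\lambda_k(J_0+(t-t_k)J_1)Y_k$. The latter equation reads
$$
\mathcal LY_k=0,\qquad\mathcal L=\partial_t-(J_0+tJ_1)D_{x_1}+J_1D_{x_2}.
$$
We have $\tau_k/\tau\le1+|v_k|$. By the mean value theorem and $\beta(1+1/a)<s\le2$,
$$
|t-t_k|\le d_k|v_k|(1+|v_k|)^2,\qquad\tau^{-s}\le o(1)\,d_k^\beta(1+|v_k|)^2,
$$
and $|t-t_k|\ge d_k/(4a)$ if $1/2\le|v_k|\le2$. The exponential factors in $Y_k$ and $Z_k$ are bounded by $\exp(2\lambda_k\tau^{-s})$, and the norms of $G_k^{\pm1}$ by $\lambda_k$. Lemma \ref{profile} therefore yields
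\begin{equation}\label{tempered}
|Y_k|+|Z_k|\le\exp\big(C_B\Lambda_ke^{|v_k|}\big),
\end{equation}
where $C_B$ does not depend on $l$ or $\Gamma$. It also yields $|Y_k|\le e^{o(\Lambda_k)}$ for $|v_k|\le2$, $|Y_k|\le e^{-(cB-o(1))\Lambda_k}$ for $1/2\le|v_k|\le2$, and $|Z_k|\le e^{(CBh+o(1))\Lambda_k}$ for $|v_k|\le2h$. Here $c$ and $C$ depend only on $a$ and $m$. We fix $B$, and then $l$, so that
\begin{equation}\label{core}
|Y_k|\le e^{-9\Lambda_k}\quad\mbox{if }\tfrac12\le|v_k|\le2,\qquad\quad|Z_k|\le e^{\Lambda_k/10}\quad\mbox{if }|v_k|\le2h .
\end{equation}

STEP II: \emph{Holomorphic cut-offs.} Consider the entire function
$$
E(z)=\pi^{-1/2}\int_0^\infty e^{-(z+\sigma)^2}\dd\sigma .
$$
It satisfies $E(z)+E(-z)=1$, $E'(z)=-\pi^{-1/2}e^{-z^2}$, and $|E(z)|\le|e^{-z^2}|$ for $\re z\ge0$. Set
$$
E_k(t)=E\big((\Gamma\Lambda_k)^{1/2}\sinh(\tau(t)-\tau_k)\big).
$$
For real $v$ and small real $y$, the real part of $\sinh(v+iy)$ has the sign of $v$, and $\re(\sinh^2(v+iy))\ge\frac12\sinh^2v-y^2$. Moreover, the $t$-derivative of the argument of $E$ is bounded by $C\Gamma^{1/2}(\Lambda_ke^{|v_k|})^2$. It follows that $|E_k|+|E_k'|\le e^{o(\Lambda_k)}$ if $|v_k|\le h$, and
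\begin{equation}\label{tails}
|E_k-\mathbf 1_{\{v_k<0\}}|+|E_k'|\le C\exp\big(-c_h\Gamma\Lambda_ke^{|v_k|}\big)\qquad\mbox{if }|v_k|\ge h,
\end{equation}
where $c_h>0$ depends only on $h$. For $k\ge2l$ define
$$
\psi_k=E_{k+1}-E_k,\qquad\chi_k=E_{k+l}-E_{k-l},
$$
$$
U_k=e^{-\Lambda_k/2}\chi_kY_k,\qquad V_k=e^{\Lambda_k/2}f'\psi_kZ_k .
$$
Notice that $\mathcal LU_k=e^{-\Lambda_k/2}\chi_k'Y_k$, $V_k\cdot U_k=f'\psi_k\chi_k$, and $\sum_k\psi_k=1-E_{2l}$.

Let $\vartheta_k=\exp(-3\Lambda_ke^{|v_k|})$. As $\Lambda_ke^{|v_k|}\ge\max\{\Lambda_k,\Lambda\}$, we have
\begin{equation}\label{sum}
\sum_k\vartheta_k\le Ce^{-2\Lambda}.
\end{equation}
If $k$ is changed by at most $l$, then $\Lambda_ke^{|v_k|}$ changes by a factor of at most $e^2$. By \eqref{f}, \eqref{tempered}, and \eqref{tails}, we can thus fix $\Gamma$ so large that the following functions are $O(\vartheta_k)$ in the indicated ranges:
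\begin{gather*}
U_k\ \mbox{ for }|v_k|>2,\qquad V_k\ \mbox{ for }|v_k|>2h,\qquad\mathcal LU_k\ \mbox{ for }|v_k|\notin[\tfrac12,2],\\
\psi_k(1-\chi_k)\ \mbox{ for all }v_k,\qquad E_k\ \mbox{ for }v_k\ge h .
\end{gather*}
For $\psi_k(1-\chi_k)$ we used that the first factor is small when $|v_k|>2h$ and the second one when $|v_k|<1/2$. In the remaining ranges, STEP I and \eqref{f} give
$$
|U_k|\le e^{-\Lambda_k/4},\qquad|V_k|\le e^{-\Lambda_k/4},\qquad|\mathcal LU_k|\le e^{-9\Lambda_k}\le e^{-6\Lambda/5}.
$$
Indeed, $\Lambda\ge0.9\Lambda_k$ if $|v_k|\le2h$, and $\Lambda\le7.4\Lambda_k$ if $|v_k|\le2$. At most $4l+1$ indices satisfy $|v_k|\le2$. Together with \eqref{sum}, this shows that
\begin{equation}\label{sums}
\sum_k(|U_k|+|V_k|)\le Ce^{-\Lambda/30},\qquad\sum_k|\mathcal LU_k|\le Ce^{-6\Lambda/5}.
\end{equation}

STEP III: \emph{The system.} For $0\le j<5l$, let $U^{(j)}$ and $V^{(j)}$ be the sums of the $U_k$ and of the $V_k$ over $k\equiv j\pmod{5l}$. If $k\ne k'$ are congruent, then $|v_k|>2$ or $|v_{k'}|>2$. By \eqref{sum} and \eqref{sums}, the corresponding products $V_k\cdot U_{k'}$ add up to $O(e^{-2\Lambda})$. Consequently,
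$$
\sum_jV^{(j)}\cdot U^{(j)}=f'\sum_k\psi_k\chi_k+O(e^{-2\Lambda})=f'+O(e^{-2\Lambda}).
$$
Define
$$
R^{(j)}=\frac{\mathcal LU^{(j)}}f,\qquad R=\frac1f\Big(f'-\sum_jV^{(j)}\cdot U^{(j)}\Big).
$$
By \eqref{f}, \eqref{sums}, and Lemma \ref{flat}, the functions $f$, $U^{(j)}$, $V^{(j)}$, $R^{(j)}$, and $R$, extended by $0$ for $t\le0$, are all of class $\{N^s_p\}$. The equations
$$
\mathcal LU^{(j)}=R^{(j)}f,\qquad\partial_tf=\sum_jV^{(j)}\cdot U^{(j)}+Rf
$$
form a system \eqref{system} for $w=(U^{(0)},\dots,U^{(5l-1)},f)$. The last component of $w$ is positive for $t>0$.
\end{proof}

We can now state the characterization announced in the introduction.

\begin{theorem}\label{characterization}
Let $M_p$ satisfy $(M.1)^*$ and $(M.2)'$. The following statements are equivalent:
\begin{enumerate}
\item[$(i)$] $M_p$ satisfies $(U)$.
\item[$(ii)$] For every square linear system with coefficients of class $\{M_p\}$, a distributional solution that vanishes on one side of a noncharacteristic $C^1$ hypersurface vanishes near it.
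\item[$(iii)$] For every system \eqref{nonlinear} with $F$ of class $\{M_p\}$, two solutions of class $\{M_p\}$ that agree on one side of a noncharacteristic $C^1$ hypersurface agree near it.
\item[$(iv)$] Statement $(iii)$ holds for first order semilinear systems in four variables with polynomial $F$.
\end{enumerate}
\end{theorem}
\begin{proof}
By Theorem \ref{main} and Corollary \ref{cor-nonlinear}, $(i)$ implies $(ii)$ and $(iii)$. Clearly $(iii)$ implies $(iv)$. Suppose that $N^s_p\subset M_p$ for some $s>1$. Then Theorem \ref{counterexample} disproves $(ii)$. To disprove $(iv)$ we use M\'etivier's device of turning the coefficient into an unknown \cite{Metivier93}. In the variables $(t,x_1,x_2,y)$, consider the polynomial system
$$
\partial_tX+\partial_yX=0,\qquad\partial_tv=A_1(t-y)D_{x_1}v+A_2D_{x_2}v+Xv
$$
for a matrix $X$ and a vector $v$. The hyperplane $t=0$ is noncharacteristic. Near the origin the system has the two solutions
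$$
\big(Q(t-y,x),\,0\big)\qquad\mbox{and}\qquad\big(Q(t-y,x),\,f(y)w(t-y,x)\big),
$$
where $f$ is again extended by $0$. Both are of class $\{M_p\}$, and they differ exactly where $0<y<t$.
\end{proof}

We close with a remark on the scope of these results.

\begin{remark}
We do not claim that the exponent $s_n$ in Theorem \ref{main} is the best possible one for a given $n$. Theorem \ref{counterexample} shows, however, that any admissible choice must tend to $1$ as $n\to\infty$.

If $(U)$ fails, the counterexample to $(iv)$ carries over to every sheaf of differential algebras that contains $\mathcal E^{\{M_p\}}$ as a subsheaf of differential algebras, such as those of \cite{DVV1}. If $(U)$ holds, uniqueness does not in general extend from $\mathcal E^{\{M_p\}}$ to the whole algebra. For example, the sequence $u_k(t,x)=\exp(k(ix-t^2/2))$ defines, by Cauchy's inequalities, an element of the algebra $\mathcal G^{\{p!\}}(\R^2)$ of \cite{DVV2} whose support is the line $t=0$. This element solves $\partial_tu=it\partial_xu$.
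\end{remark}

\end{document}
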